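\documentclass[10pt,reqno]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[a4paper]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\An}{\mathscr A_\mu(L)}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cU}{\mathcal U}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\sE}{\mathsf E}
\newcommand{\eps}{\varepsilon}
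\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator*{\esssup}{ess\,sup}

\begin{document}

\title{The Lyapunov spectra of conservative Anosov diffeomorphisms of codimension one}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Carrasco and Saghin raised the top Lyapunov exponent of high powers of hyperbolic automorphisms of $\T^3$ by a conservative Anosov deformation. We determine, in every dimension, all the Lyapunov spectra of smooth conservative Anosov diffeomorphisms homotopic to a given automorphism $L$ of codimension one. Besides the classical restrictions coming from volume and entropy there is exactly one more: the multiplicity of an exponent exceeds its multiplicity for $L$ by at most one. Every spectrum allowed by these conditions is attained by a real-analytic map.
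\end{abstract}

\section{Introduction}

Let $L\in\mathrm{GL}(d,\Z)$ be hyperbolic and let $\mu$ be the Haar measure of $\T^d$. We write $\An$ for the set of $C^\infty$ Anosov diffeomorphisms that preserve $\mu$ and are homotopic to $L$. Such a map is ergodic, so its Lyapunov exponents, repeated according to multiplicity, form a list $\chi_1\ge\dots\ge\chi_d$ called its \emph{spectrum}. The spectrum of $L$ is denoted
\[
\lambda_1\ge\dots\ge\lambda_u>0>\lambda_{u+1}\ge\dots\ge\lambda_d .
\]
Every $f\in\An$ is topologically conjugate to $L$ \cite{Fra,Man}, and so has $u$ positive exponents. By conservation of volume, Pesin's formula and the variational principle, a list $\eta_1\ge\dots\ge\eta_u>0>\eta_{u+1}\ge\dots\ge\eta_d$ can be the spectrum of $f$ only if
\begin{enumerate}
\item[a)] $\eta_1+\dots+\eta_d=0$;
\item[b)] $\eta_1+\dots+\eta_u\le\lambda_1+\dots+\lambda_u$.
\end{enumerate}

\noindent\textbf{Question: Strong flexibility} (Problem 1.3 in \cite{BKRH}, Question 1 in \cite{CS}). Are a) and b) the only restrictions?

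\subsection{Flexibility in codimension one}

Bochi, Katok and Rodriguez Hertz \cite{BKRH} treated automorphisms with simple spectrum. They realized the lists without repetitions whose proper partial sums are all smaller than those of $L$. Carrasco and Saghin went beyond this range. Their Theorem A in \cite{CS} concerns an automorphism of $\T^3$ with three distinct positive eigenvalues and $u=2$. It says that for some $n$ there is a map in $\mathscr A_\mu(L^n)$ whose top exponent is larger than $n\lambda_1$. Their method gains up to two thirds of $n\lambda_2$. They ask whether the iterate is needed, and whether the top exponent can approach the entropy.

Recall that $L$ has \emph{codimension one} if $u=1$ or $u=d-1$, as is always the case on $\T^3$. For these automorphisms we answer the Question completely.

\begin{theoremA}
Let $L$ be a hyperbolic automorphism of $\T^d$ of codimension one. A list $\eta_1\ge\dots\ge\eta_u>0>\eta_{u+1}\ge\dots\ge\eta_d$ is the spectrum of some $f\in\An$ if and only if it satisfies {\rm a)}, {\rm b)} and
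\begin{enumerate}
\item[\rm c)] a number that occurs $k$ times among the $\eta_i$ occurs at least $k-1$ times among the $\lambda_i$.
\end{enumerate}
In that case $f$ can be chosen real-analytic.
\end{theoremA}

In particular no iterate is needed in \cite{CS}, and the top exponent takes every value strictly between $0$ and the entropy of $L$. Equality is allowed in b). On the other hand, a repeated exponent of $f$ is always an exponent of $L$, wherever it sits in the spectrum. By Lemma \ref{l.smyth} its multiplicity is at most three.

Theorem A combines two results. The first is a construction, valid in any codimension, which keeps a chosen part of the linear spectrum and prescribes the rest.

\begin{theoremB}
Let $L$ be a hyperbolic automorphism of $\T^d$ and let $V\subset\R^d$ be an invariant subspace. Let $\xi$ be a list of $\dim V$ distinct nonzero numbers with the same sum, and the same number of positive entries, as the spectrum of $L|V$. If both signs occur, assume that the sum of the positive entries is strictly smaller than for $L|V$. Then there is a real-analytic $f\in\An$ whose spectrum consists of $\xi$ and the spectrum of $L$ on $\R^d/V$.
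\end{theoremB}

The second says that in codimension one there is no other way to repeat an exponent. It assumes neither domination inside the unstable bundle nor closeness to $L$.

\begin{theoremC}
If $L$ has codimension one, the spectrum of every $f\in\An$ is the union of a sublist of the spectrum of $L$ and a list without repetitions.
\end{theoremC}

\begin{remark}
For $2\le u\le d-2$ we prove only Theorem B and obtain no classification. The proof of Theorem C uses derivatives of all orders.
\end{remark}

\subsection{Ideas of the proofs}

For Theorem B we perturb $L$ on the base of a tall tower, with several parameters, and conclude by a topological argument. This scheme comes from \cite{BKRH}. As in \cite{CS}, the perturbations are large shears tangent to an invariant linear foliation. We split $L^N$ into factors acting on one or two coordinates, and use shears to redirect or cancel each factor on most of the space. Sawtooth shears of this kind are used for endomorphisms by Andersson \cite{And}. To bound the exponents from below we follow \cite{BC,CS} and push forward vector fields along unstable plaques. Here the fields may become very irregular. Polynomial approximation, in the spirit of Yomdin \cite{Yom}, shows that on average they recover.

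For Theorem C suppose that the stable bundle is a line. By the invariance principle \cite{Led,AV}, a repeated exponent produces a measurable object invariant under holonomies. The main step, Proposition \ref{p.core}, extracts from it a smooth geometric structure on the unstable leaves. This is possible because the stable contraction exceeds every difference of unstable exponents. We then take a smallest holonomy invariant subfoliation of the unstable foliation. Transversally to it $f$ is linear; see \cite{GS,KS25} for related statements under domination. Along it, results of Cartan and Tanaka leave three cases. In one the structure group is so large that the exponents are simple. In the other two the conjugacy with $L$ is smooth along the leaves. There we use ideas from the work of Ghys on holomorphic systems \cite{Ghy} and from the theory of rigid structures \cite{Gro,BFL}.

\subsection*{Organization of the article}

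Section \ref{s.prel} gathers the background for Theorems A and C. Section \ref{s.lower} contains an abstract lower bound for cocycles, Section \ref{s.deform} builds the perturbations, and Section \ref{s.B} proves Theorem B. Invariant structures are studied in Section \ref{s.struct}, and Theorems C and A are proved in Sections \ref{s.C} and \ref{s.A}.

\section{Preliminaries}\label{s.prel}

We write $E^u\oplus E^s$ for the hyperbolic splitting of $L$ and $E^u_f\oplus E^s_f$ for that of $f$. If a cocycle acts on a bundle $E$, then $E^\chi$, $E^{\le\chi}$, etc.\ denote its Oseledets spaces and their sums. A measurable invariant subbundle is the sum of its intersections with the Oseledets spaces. In this section $d\ge3$, $\dim E^s=1$ and $f\in\An$.

\subsection{Codimension one}

On an invariant rational subspace, and on the quotient by it, $L$ has determinant $\pm1$. There is only one contracting eigenvalue, so $L$ and its powers are irreducible over $\mathbb Q$. Hence every nonzero invariant subspace is dense in $\T^d$, and the projection of $\Z^d$ to $E^u$ is dense.

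\begin{lemma}[Smyth \cite{Smy}]\label{l.smyth}
Every exponent of $L$ has multiplicity at most two.
\end{lemma}

\begin{proof}
The eigenvalues are simple. If $|\alpha|=|\beta|$, apply to $\alpha\bar\alpha=\beta\bar\beta$ a Galois automorphism that takes $\alpha$ to the contracting eigenvalue. The left side gets modulus less than one, so $\beta$ or $\bar\beta$ is also taken to that eigenvalue. Thus $\beta\in\{\alpha,\bar\alpha\}$.
\end{proof}

The bundles $E^u_f$ and $E^s_f$ are $C^{1+\beta}$ for some $\beta>0$, by the section theorem \cite{HPS}. For $E^u_f$ this holds because it has codimension one. For $E^s_f$, conservation of volume bounds $\|Df^n|E^s_f\|\,\|Df^n|E^u_f\|$, so the product of this quantity with $\|(Df^n|E^u_f)^{-1}\|$ decays exponentially. In particular stable holonomies are $C^1$.

Lift $f$ and the conjugacy $h$ to $\R^d$, so that $hf=Lh$. Let $\Gamma$ be the group generated by $f$ and $\Z^d$. It acts on the space $Q$ of stable leaves in $\R^d$, which is a $C^1$ manifold. The unstable component of $h$ is a homeomorphism $\pi:Q\to E^u$, and in this coordinate $\Z^d$ acts by a dense group of translations. Each unstable leaf is a copy of $Q$, carrying its own $C^\infty$ structure.

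A finite index subgroup of $\Gamma$ contains $k\Z^d$ and $f^k$ for some $k$. Passing to the group they generate means passing to a finite cover and an iterate, which does not affect Theorem C.

\subsection{Normal forms and the invariance principle}

A \emph{tensor bundle} is a finite direct sum of bundles $TQ^{\otimes a}\otimes T^*Q^{\otimes b}$. We also regard it as a bundle over the torus, built from $E^u_f$.

Let $\nu$ be an ergodic measure of $f$. By \cite[Corollary 2.4 and Theorem 2.5]{KS17}, on a full measure union of unstable leaves there is a measurable family of $C^\infty$ diffeomorphisms $\Psi_x:W^u(x)\to E^u_f(x)$ with the following properties. In these charts, $f$ and the changes of chart within a leaf belong to a group of polynomial automorphisms of bounded degree, generated by translations and sub-resonance maps. Their derivatives preserve the spaces $E^{\ge\chi}$ and act by constant matrices on $E^{\ge\chi}/E^{>\chi}$. So these quotients have a smooth invariant parallel transport along the leaves.

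A tensor field on a leaf is \emph{polynomial} if it is so in these charts. For a given tensor bundle, let $\cP^k_x$ be the span of the images, under the above group, of the fields of degree at most $k$. It is finite dimensional, depends only on the leaf, and $f_*\cP^k_x=\cP^k_{fx}$.

\begin{lemma}\label{l.ip}
Let $E^\chi\subset E^u_f$ be an Oseledets bundle for $\mu$, and let $(\varrho_x)$ be an invariant measurable family of probabilities on $\mathbb PE^\chi_x$. On a set of full measure, $\varrho$ is invariant under stable holonomy on $E^{\le\chi}/E^{<\chi}$ and under unstable parallel transport on $E^{\ge\chi}/E^{>\chi}$.
\end{lemma}

\begin{proof}
We use Ledrappier's theorem \cite{Led}. Let $B$ be a cocycle with a single exponent over an invertible system $g$, with $\log\|B^{\pm1}\|$ integrable. If $B$ is measurable for a generating $\sigma$-algebra $\mathcal B\supset g^{-1}\mathcal B$, then so is, modulo zero, every invariant family of projective measures.

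Let $g=f$ or $f^{-1}$, and let $\zeta$ be the partition into local stable leaves of $g$ given by a Markov partition. Average the metric of the quotient bundle over each atom by means of the transport, and choose a parallel orthonormal frame on each atom. In these frames $Dg$ is a matrix $B$ that is constant on atoms. Its inverse is bounded because $g\zeta(x)\subset\zeta(gx)$. The function $\log|\det B|$ is bounded below and measurably cohomologous to a bounded function, so it is integrable. Hence $\log\|B\|$ is integrable, and $\varrho$ is parallel on atoms. Finally, two typical points of a leaf have iterates in a common atom.
\end{proof}

\subsection{Prolongations}\label{ss.tanaka}

Let $\m=\m_1\oplus\m_2\oplus\cdots$ be a graded nilpotent real Lie algebra generated by $\m_1$. Let $\g_0$ be a Lie algebra of derivations that preserve the grading, acting irreducibly on $\m_1$. On the simply connected group of $\m$, regard $\m_1$ as a space of left invariant fields. The \emph{prolongation} of $(\m,\g_0)$ is the space of polynomial vector fields $X$ such that, at every point, $Z\mapsto[Z,X]$ maps $\m_1$ to itself by an element of $\g_0$. We need two classical facts.
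\begin{itemize}
\item[(T)] If the prolongation is infinite dimensional, then some element of $\g_0^\C$ has rank one on $\m_1^\C$ and vanishes on $\m_i^\C$ for $i\ge2$. This is Tanaka's criterion \cite[\S6, \S11]{Tan} combined with the rank one criterion for infinite type; see also \cite{DR}.
\item[(C)] An irreducible complex linear Lie algebra that contains an element of rank one is $\mathfrak{sl}$, $\mathfrak{gl}$, $\mathfrak{sp}$ or $\mathfrak{sp}\oplus\C I$, in the standard representation (Cartan; see \cite{GQS}).
\end{itemize}

\section{A lower bound for the growth of cocycles}\label{s.lower}

In Sections \ref{s.lower}--\ref{s.B} the codimension is arbitrary. We fix an invariant subspace $V=V^u\oplus V^s$ with $m=\dim V\ge2$ and $p=\dim V^u\ge1$. We give it a Euclidean norm for which the splitting is orthogonal, and $L$ expands $V^u$ and contracts $V^s$.

A smooth vector field is \emph{admissible} if it is divergence free and takes values in $V$. Let $\cD$ be the set of maps $L\circ g$, where $g$ is a composition of time one maps of admissible fields on $\T^d$. For $f\in\cD$ the derivative preserves $V$ and induces $L$ on $\R^d/V$. Its restriction $D_Vf$ has the same determinant as $L|V$.

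Fix constants $C\ge1$ and $0<\eps<\kappa\le1$, an integer $k>2C/\eps$, and a large integer $N$. Put $R=e^{\kappa N}$, and let $B(r)$ be the closed ball of radius $r$ in $V^u$. A \emph{plaque} of radius $r$ at $z$ is a map
\[
P(x)=z+x+\gamma(x),\qquad \gamma:B(2r)\to V^s,\quad\gamma(0)=0,\quad\|D^i\gamma\|\le1/R\quad(1\le i\le k).
\]
Consider a map $f\in\cD$, a smooth cocycle $A:\T^d\to\mathrm{GL}(d',\R)$ with iterates $A^{(n)}$, and a bounded Borel function $\phi$ with Birkhoff sums $S_n\phi$. Consider also a Borel set $\Omega$ and a Borel function $\tau:\Omega\to\{N,\dots,2N-1\}$ such that $f^{\tau(z)}z\in\Omega$.

\begin{definition}
These data are adapted if the following hold for every $z\in\Omega$, with $\tau=\tau(z)$, and every plaque $P$ at $z$ of radius $s\le e^{-\eps N}$.
\begin{itemize}
\item[\rm H1] $f^\tau(P(x))=f^\tau z+T(x)+\gamma'(T(x))$, where $T$ is an embedding into $V^u$ whose Jacobian varies by a factor at most $2$, the map $\gamma'$ takes values in $V^s$, and $\|D^iT^{-1}\|\le R^{-4i}$, $\|D^i\gamma'\|\le1/R$ for $1\le i\le k$.
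\item[\rm H2] The matrix function $A^{(\tau)}\circ P$, its first $k$ derivatives, its inverse, and the numbers $e^{\pm S_\tau\phi(z)}$ are bounded by $e^{CN}$.
\item[\rm H3] If $s\ge e^{-2\eps N}$ and $X:B(2s)\to\R^{d'}$ stays within $1/R$ of a fixed unit vector, then $\sup_x|A^{(\tau)}(P(x))X(x)|\ge e^{S_\tau\phi(z)+\eps N}$.
\end{itemize}
\end{definition}

\begin{theorem}\label{t.lower}
There are $\theta>0$ and $N_0$, depending only on $d,d',C,\kappa,\eps,k$, such that adapted data with $N\ge N_0$ satisfy
\[
\int_\Omega\Big(\frac{e^{S_n\phi}}{\|A^{(n)}\|}\Big)^\theta d\mu\le K\qquad\text{for all }n\ge0 .
\]
Here $K$ depends only on $N$, $\theta$ and upper bounds for $|\phi|$ and $\|A^{-1}\|$.
\end{theorem}

\begin{proof}
Put $\vartheta=1/(2k)$ and $\theta=\eps\vartheta/(4C)$. The letter $c$ denotes constants independent of $N$. A \emph{pair} of radius $r\le R$ consists of a plaque $P$ of radius $r$ and a field $X:B(2r)\to\R^{d'}$ with $|X(0)|=1$ and $\|D^iX\|\le(4r)^{-i}$ for $1\le i\le k$. Note that $\frac12\le|X|\le\frac32$. Define
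\[
W_n(z,v)=\Big(\frac{e^{S_n\phi(z)}|v|}{|A^{(n)}(z)v|}\Big)^\theta,\qquad
Z_n=\sup_{\text{pairs}}\Big(\frac rR\Big)^{\vartheta}\frac1{|B(r)|}\int_{B(r)\cap P^{-1}\Omega}W_n(P(x),X(x))\,dx .
\]
Averaging over flat plaques of radius $R$ with a constant field shows that the integral in the statement is at most $Z_n$. So it is enough to prove, for $n\ge2N$, that $Z_n\le Z:=\max_{N\le\tau<2N}Z_{n-\tau}$.

Fix a pair and let $s=e^{-\eps N}r/R$. Sort the points of $B(r)\cap P^{-1}\Omega$ by the value of $\tau$ and the integer part of $S_\tau\phi$. There are at most $cN^2$ classes. Cover each class by balls of radius $s$ centered at a maximal $s$-separated subset of it. The total volume of all these balls is at most $cN^2|B(r)|$. Fix one ball $B$, let $Y\subset B$ be the points of its class, and let $\tau$ and $\Phi=S_\tau\phi$ be the values at its center.

On the doubled ball $2B$ put
\[
w(x)=A^{(\tau)}(P(x))X(x),\qquad \bar w=\sup_{2B}|w|,\qquad q(x)=|w(x)|/\bar w .
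\]
By H2 we have $|w|\ge\frac12e^{-CN}$ and $s^k\|D^kw\|\le ce^{(C-k\eps)N}$. As $k\eps>2C$, after rescaling $2B$ to unit size $w$ differs in $C^k$ from a polynomial of degree less than $k$ by $o(\inf|w|)$. For such a polynomial, the set where its norm is below $t$ times its maximum has relative measure at most $ct^{1/(k-1)}$ \cite{BG}. Together with the equivalence of norms on polynomials this gives
\begin{equation}\label{e.remez}
\|D^iw\|\le c\,\bar w\,s^{-i}\quad(1\le i\le k),\qquad \int_{2B}q^{-1/k}\,dx\le c|B| .
\end{equation}

For $x\in Y$ let $r_x=\min\{R,R^2rq(x)\}$. By H1 the set $T(2B)$ contains the ball of radius $R^4s=R^3re^{-\eps N}$ about $T(x)$. On it, the $i$-th derivative of $w\circ T^{-1}/|w(x)|$ is at most $cq(x)^{-1}(R^4s)^{-i}\le(4r_x)^{-i}$. So this field and $\gamma'$ define a pair of radius $r_x$ at $f^\tau P(x)$.

By Besicovitch's theorem, some of the balls of radius $r_x$ about the points $T(x)$ cover $T(Y)$ with multiplicity at most $c$. On the preimage of each of them $q$ is within a factor $2$ of $q(x)$. Split $W_n$ into the factors of the first $\tau$ and the last $n-\tau$ iterates, and use $R/r_x\le q(x)^{-1}\max\{1,1/(Rr)\}$. We get
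\[
\int_YW_n\,dx\le cZ\Big(\frac{e^\Phi}{\bar w}\Big)^\theta\max\Big\{1,\frac1{Rr}\Big\}^{\vartheta}\int_{2B}q^{-\theta-\vartheta}\,dx .
\]
Since $\theta+\vartheta\le1/k$, \eqref{e.remez} yields
\[
\Big(\frac rR\Big)^\vartheta\frac1{|B|}\int_YW_n\,dx\le cZ\Big(\frac{e^\Phi}{\bar w}\Big)^\theta\max\Big\{\frac rR,\frac1{R^2}\Big\}^\vartheta .
\]
If $r\ge Re^{-\eps N}$, then H3 applies and the right side is at most $cZe^{-\theta\eps N}$. Otherwise H2 bounds it by $cZe^{2C\theta N-\eps\vartheta N}=cZe^{-\eps\vartheta N/2}$. For large $N$ both gains beat the factor $cN^2$.
\end{proof}

\section{Deforming the automorphism: preparations for Theorem B}\label{s.deform}

Let $\cK$ be a compact set of lists $\eta_1>\dots>\eta_m$ of nonzero numbers with $p$ positive entries, such that
\[
\eta_1+\dots+\eta_m=\log|\det(L|V)|,\qquad \eta_1+\dots+\eta_p\le\log|\det(L|V^u)| .
\]
Let $\cH(\rho)$ be the set of invertible linear maps $M$ of $V^u\oplus V^s$ such that
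\[
M(x,y)=(x',y')\quad\Longrightarrow\quad\max\{|x|,|y'|\}\le\rho\max\{|x'|,|y|\}.
\]
For $\rho<1$ this set is closed under products, and under multiplication by $L$.

\subsection{Redistributing the expansion}

\begin{lemma}\label{l.linear}
There are $J$, $\kappa\in(0,1]$ and $C_0$ with the following property. For $\delta\in(0,1)$ and all large $N$ there are maps $\n_i=w_i\otimes\ell_i$, $1\le i\le J$, with $w_i\in V$, $0\ne\ell_i\in V^*$ continuous in $\eta\in\cK$ and $\ell_i(w_i)=0$, such that
\[
M(t)=L^N(I+t_1\n_1)\cdots(I+t_J\n_J)
\]
belongs to $\cH(R^{-6})$ and satisfies $\|M(t)^{\pm1}\|\le e^{C_0N}$ for all $t\in[-2/\delta,1]^J$. Moreover, $M(1,\dots,1)$ has singular values $e^{N\eta_i}$.
\end{lemma}

\begin{proof}
Let $H=R^4I\oplus R^{-4}I$ and $n_0=p^2+(m-p)^2+p(m-p)$. By polar decomposition, $L^N|V=OH^{2n_0}D$, where $O$ is orthogonal and preserves the splitting, and
\[
D=\diag(e^{a_1},\dots,e^{a_p},e^{-a_{p+1}},\dots,e^{-a_m})
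\]
in an orthonormal basis $(e_i)$ adapted to the splitting. Put $a_i'=N|\eta_i|-8n_0\kappa N$. If $\kappa$ is small and $N$ is large, all $a_i$ and $a'_i$ are positive. Let $a^u,a^s$ be the sums of the $a_i$ over the unstable and the stable indices. Then
\[
\Delta:=a^u-\sum_{i\le p}a_i'=a^s-\sum_{i>p}a_i'\ge0 .
\]
We write $D$ as a product of $n_0$ diagonal factors and insert transvections in each.

For every ordered pair $i,j$ of unstable indices take the factor that multiplies $e_i$ by $\exp(a_ia_j'/a^u)$. If $i\ne j$, conjugate it by a quarter turn of the plane $(e_i,e_j)$, which is a product of three transvections. It now acts on $e_j$. Do the same for pairs of stable indices, with $\exp(-a_ia_j'/a^s)$.

For $i$ unstable and $j$ stable take the factor $A^2$ in the plane $(e_i,e_j)$, where $A=\diag(e^{s/2},e^{-s/2})$ and $s=\Delta a_ia_j/(a^ua^s)$. If $a=e^s(1+b)\neq0$, then
\begin{equation}\label{e.erase}
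A\begin{pmatrix}1+b&-b\\ b&1-b\end{pmatrix}A=
\begin{pmatrix}1&0\\ b/a&1\end{pmatrix}\begin{pmatrix}a&0\\0&1/a\end{pmatrix}\begin{pmatrix}1&-b/a\\0&1\end{pmatrix}.
\end{equation}
Insert the middle transvection with $b=e^{-s}-1$, so that $a=1$. One more transvection on each side turns the factor into the identity.

The original factors have product $D$. The modified ones have as product the same matrix with $a_i'$ in place of $a_i$.

Now replace each inserted transvection $I+\n$ by $I+t\n$, with its own parameter $t\in[-2/\delta,1]$. Every modified factor $F$ stays in $\cH(c_\delta)$, with $c_\delta$ independent of $N$. This is clear for factors of the first kind. For the second kind it follows from \eqref{e.erase}, since $a\ge1$ and $b$ is bounded. Hence $HFH\in\cH(c_\delta R^{-8})$. Define $M(t)=O\prod HFH$. Moving the diagonal matrices to the left conjugates the transvections and gives the stated form. The norm bound follows by multiplying the norms of the factors.
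\end{proof}

\begin{lemma}\label{l.shear}
Let $B\subset(0,1)^d$ be a nonempty open set. There is a composition $g_\eta$ of time one maps of $J$ admissible fields, supported in $B$ and continuous in $\eta$, such that $L^ND_Vg_\eta(z)$ is uniformly as close as we wish to $M(t(z))$ for some $t(z)\in[-2/\delta,1]^J$. Moreover $t(z)=(1,\dots,1)$ on a set $G_\eta\subset B$ of measure at least $(1-2J\delta)\mu(B)$.
\end{lemma}

\begin{proof}
Take a smooth $1$-periodic function $\Phi$ with $-2/\delta\le\Phi''\le1$ and $\Phi''=1$ on an interval of length $1-\delta$. Take a bump function $0\le\beta\le1$ supported in $B$, equal to $1$ on a finite union of cubes of relative measure greater than $1-\delta$. Given $\n_i=w\otimes\ell$, extend $\ell$ to $\R^d$ and choose $w'\in V$ with $\ell(w')=1$. Put
\[
U=\omega^{-2}\beta\cdot\Phi(\omega\ell),\qquad Y=(\partial_{w'}U)w-(\partial_wU)w' .
\]
This field is admissible. As $\omega\to\infty$ we have $D_VY=\beta\Phi''(\omega\ell)\n_i+O(1/\omega)$, while $\beta$ and $\omega\ell$ change by $O(1/\omega)$ along orbits in unit time. So the time one map has derivative $I+\beta\Phi''(\omega\ell)\n_i+O(1/\omega)$ along $V$. For large $\omega$ the coefficient is $1$ on a subset of $B$ of relative measure at least $1-2\delta$. Compose these maps; each preserves $B$ and $\mu$.
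\end{proof}

\subsection{Spreading the directions}

The next perturbation prevents vectors from staying aligned with the weak directions of $M(1,\dots,1)$. Fix a unit vector $e\in V^u$.

\begin{lemma}\label{l.spread}
Given $\delta>0$ there are a time one map $g_0$ of an admissible field compactly supported in $(0,1)^d$, with $\|D_Vg_0-I\|\le1/10$, a compact set $K_0\subset(0,1)^d$ of measure greater than $1-\delta$, an integer $l\ge1$ and $c_0>0$ such that
\[
\max_{|s|\le r}\big|\langle\Lambda^jD_Vg_0(z+se)v,v'\rangle\big|\ge c_0r^l
\]
for all $z\in K_0$, $r\le c_0$, $1\le j\le m$ and unit vectors $v,v'\in\Lambda^jV$.
\end{lemma}

\begin{proof}
By the Poincar\'e lemma along $V$, an admissible field on $\R^d$ has a potential, so it can be cut off. By Burnside's theorem there are $\mathfrak a_1,\dots,\mathfrak a_n\in\mathfrak{sl}(V)$ such that the maps $\Lambda^j\exp\mathfrak a_i$ span $\mathrm{End}(\Lambda^jV)$ for every $j$. Take a compactly supported admissible field that vanishes at each point $ie$ and has derivative $\mathfrak a_i$ there along $V$. Convolve it with a narrow Gaussian, and let $\varphi_t$ be the resulting real-analytic flow.

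The maps $\Lambda^jD_V\varphi_t(z+ie)$ span for $(t,z)=(1,0)$, hence for almost every $(t,z)$. For these $(t,z)$, finitely many Taylor coefficients of $s\mapsto\Lambda^jD_V\varphi_t(z+se)$ at $0$ span as well. Cut the field off outside a neighborhood of a large closed cube in $(0,1)^d$, and let $g_0$ be its time $t$ map for a small typical $t$. On a large compact subset $K_0$ of that cube the coefficients up to a fixed order $l$ span. Taylor's formula and compactness give the bound.
\end{proof}

\subsection{The family of Anosov maps}

\begin{proposition}\label{p.family}
For small $\delta>0$ there are maps $f_\eta\in\cD$, built from admissible fields that depend continuously on $\eta\in\cK$, with the following property. For each $\eta$ there are $K,\theta>0$ and bounded Borel functions $\phi_j^\pm$ such that every $f\in\cD$ which is $C^\infty$ close to $f_\eta$ is Anosov and satisfies
\begin{equation}\label{e.bounds}
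\|\Lambda^jD_Vf^n\|\le Ke^{S_n\phi_j^+},\qquad\int\Big(\frac{e^{S_n\phi_j^-}}{\|\Lambda^jD_Vf^n\|}\Big)^\theta d\mu\le K
\end{equation}
for $n\ge0$ and $1\le j\le m$. Moreover $\int\phi_j^\pm\,d\mu=\eta_1+\dots+\eta_j+O(\delta)$, uniformly on $\cK$.
\end{proposition}

\begin{proof}
\emph{Construction.} Take $J,\kappa,C_0$ from Lemma \ref{l.linear}. Take $C_1$ large compared with $mC_0$, $m\log\|L^{\pm1}|V\|$ and $m\max_\cK|\eta|$, and put $C=10C_1$. Given $\delta$, take $g_0$ and $l$ from Lemma \ref{l.spread}. Then choose $\eps$ with $(2l+1)\eps<\min\{\kappa,\delta\}$, then $k>2C/\eps$, and then $N$ large.

By Rokhlin's lemma and regularity of $\mu$, there are an open set $B$ with $N\mu(B)>1-\delta$ and a compact neighborhood $S\subset(0,1)^d$ of $\overline B$ with $L^iS\cap S=\emptyset$ for $0<i<N$. Take $g_\eta$ from Lemma \ref{l.shear}, with such precision that $L^ND_Vg_\eta\in\cH(R^{-5})$ and that its singular values are within a factor $2$ of those of $M(t(z))$.

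Last, take a grid of very small mesh $\varsigma$. Let $g_*$ be a rescaled copy of $g_0$ in each cube of the grid contained in $B$, and the identity elsewhere. Put
\[
f_\eta=L\circ g_\eta\circ g_* .
\]
Let $G$ be the part of $G_\eta$ covered by the copies of $K_0$. Then $N\mu(G)=1-O(\delta)$. We multiply the norm of $V$ by $1/\varsigma$, so that $g_*$ has the same derivative bounds as $g_0$.

\emph{The steps.} For $f$ close to $f_\eta$, visits to $S$ are at least $N$ apart. Let $\Omega$ be the set of points that avoid $S$ at the times $1,\dots,N-1$. Let $\tau(z)$ be the time of the next visit if it is less than $2N$, and $N$ otherwise. Then $f^{\tau(z)}z\in\Omega$, and every point enters $\Omega$ within $N$ iterates.

Let $z\in\Omega$ and $M=L^\tau D_Vg_\eta(z)\in\cH(R^{-5})$. The Lipschitz constant of $f_\eta$ is bounded independently of $\varsigma$. So, for $\varsigma$ small and $f$ close to $f_\eta$, we have $f_\eta^\tau=L^\tau g_\eta g_*$ on the unit ball about $z$ in $z+V$. Hence on this ball $f^\tau$ is as close as we wish in $C^{k+1}$ to $M\circ g_*$, up to a translation. This is uniform in $z$ and $\eta$. It suffices to check H1--H3 for this model, with room to spare.

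\emph{H1 and H2.} The relation $M(x,y)=(x',y')$ can be solved as $x=M_1x'+M_2y$, $y'=M_3x'+M_4y$, with $\|M_i\|\le R^{-5}$ and $M_1$ invertible. Write $g_*(P(x))-g_*(z)=(x_1(x),y_1(x))$ and $\psi=x_1-M_2y_1$. Then $\|D\psi-I\|\le\frac12$, and the first $k$ derivatives of $\psi^{\pm1}$ are bounded independently of $N$. We have
\[
T=M_1^{-1}\psi,\qquad\gamma'=M_3+M_4\,y_1\circ T^{-1}.
\]
So $\|D^iT^{-1}\|\le cR^{-5i}$ and $\|D^i\gamma'\|\le cR^{-5}$, and the Jacobian varies by a factor $1+O(e^{-\eps N})$. This proves H1. Take $A=\Lambda^jD_Vf$ and $\phi=\phi_j^-$, where
\[
\phi_j^\pm=\pm C_1(1-N\mathbf 1_G)+N\mathbf 1_G\cdot(\Sigma_j\pm\delta),\qquad\Sigma_j=\eta_1+\dots+\eta_j .
\]
These functions have the stated integrals. The sum $S_\tau\phi_j^\pm(z)$ is $\pm C_1\tau$ if $z\notin G$, and $N(\Sigma_j\pm\delta)\pm C_1(\tau-N)$ if $z\in G$. The choice of $C_1$ and $C$ gives H2, and also $\|A^{(\tau)}(z)\|\le e^{S_\tau\phi_j^+(z)}$.

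\emph{H3.} For $z\notin G$ it follows from the bound on $M^{-1}$. For $z\in G$ there is a unit vector $v'$ such that
\[
|\Lambda^jMv|\ge2^{-m}e^{N\Sigma_j-C_1(\tau-N)}|\langle v,v'\rangle|\quad\text{for all }v .
\]
Apply Lemma \ref{l.spread} with $r=e^{-2\eps N}$. The errors due to $\gamma$ and to the variation of $X$ are $O(1/R)$, which is negligible compared with $e^{-2l\eps N}$. Since $(2l+1)\eps<\delta$, H3 follows. Theorem \ref{t.lower} now gives \eqref{e.bounds}; incomplete steps at the two ends of an orbit segment only change $K$.

\emph{Hyperbolicity.} Suppose that a tangent vector has a bounded full orbit under $Df$. It lies in $V$, since $L$ is hyperbolic on $\R^d/V$. Cut its orbit into steps of length in $[N,2N)$ with visits to $S$ only at the beginnings. As above, the derivative of each step belongs to $\cH(\frac12)$. So the supremum of the norms of the two components at the cutting times is at most half of itself, and the vector is zero. By Ma\~n\'e's theorem \cite{Mane}, a diffeomorphism without nonzero bounded tangent orbits has a hyperbolic nonwandering set. Here that set is the whole torus.
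\end{proof}

\section{Proof of Theorem B}\label{s.B}

If $\dim V\le1$ take $f=L$. If $V^u=0$, work with $L^{-1}$ and invert the result. Otherwise let $\cK$ be a small closed ball about $\xi$ in the hyperplane of lists with the same sum. By the hypotheses it satisfies the conditions of Section \ref{s.deform}.

Let $\chi(f)$ be the spectrum of $D_Vf$. By \eqref{e.bounds}, the Borel--Cantelli lemma and Birkhoff's theorem, $\chi(f)=\eta+O(\delta)$ for $f\in\cD$ near $f_\eta$.

\begin{lemma}
If $\delta$ is small, $\chi$ is continuous on a $C^\infty$ neighborhood of each $f_\eta$ in $\cD$.
\end{lemma}

\begin{proof}
Let $f_i\to f_\infty$ in the neighborhood given by Proposition \ref{p.family}, and let $\alpha>0$ be small. Choose $T$ so that the averages of the functions $\phi_j^\pm$ over $T$ backward iterates of $f_\infty$ are within $\alpha^2$ of their means in $L^1$. The same then holds for $f_i$ with $i$ large. Apply the maximal ergodic inequality to the centered averages, and Markov's inequality to \eqref{e.bounds}. We find $n_0$, independent of $i$ large or infinite, such that outside a set of measure $O(\alpha)$ the matrices $M_n=D_Vf_i^n(f_i^{-n}z)$ satisfy
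\[
\tfrac1n\log\|\Lambda^jM_n\|=\eta_1+\dots+\eta_j+O(\delta+\alpha)\qquad(n\ge n_0,\ 1\le j\le m).
\]
The $\eta_j$ are distinct, so consecutive singular values of $M_n$ have ratio at most $e^{-\gamma n}$, with $\gamma>0$ fixed.

Let $U_n$ be the span of the $j$ longest axes of the image of the unit ball under $M_n$. Since $M_{n+1}$ is $M_n$ times a matrix that is bounded together with its inverse, $\dist(U_n,U_{n+1})\le ce^{-\gamma n}$. So $U_n$ is within $ce^{-\gamma n}$ of its limit $U^i(z)$, the sum of the $j$ fastest Oseledets lines of $f_i$. For fixed $n$, the space $U_n$ is continuous in $f_i$ where the singular values are distinct. Hence $U^i\to U^\infty$ in measure. The sum of the first $j$ exponents is the integral of the logarithm of the Jacobian of $f_i$ on $U^i$, and therefore converges.
\end{proof}

Replace the fields that define $f_\eta$ by their Fej\'er means of a fixed high order. These are admissible trigonometric polynomials. By compactness of $\cK$ we obtain a continuous family of real-analytic maps $\tilde f_\eta\in\An\cap\cD$ such that $\chi(\tilde f_\eta)$ is continuous and equals $\eta+O(\delta)$. For small $\delta$ the map $\eta\mapsto\xi+\eta-\chi(\tilde f_\eta)$ sends $\cK$ to itself. By Brouwer's theorem it has a fixed point, and there $\chi(\tilde f_\eta)=\xi$. The remaining exponents are those of $L$ on $\R^d/V$. \qed

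\section{Invariant structures: preparations for Theorem C}\label{s.struct}

We return to the setting of Section \ref{s.prel}.

\begin{definition}
A structure is a continuous subbundle of a tensor bundle over $Q$ that is invariant under a finite index subgroup of $\Gamma$ and is $C^\infty$ on every unstable leaf, with leafwise derivatives continuous on $\R^d$.
\end{definition}

\subsection{From measurable bundles to structures}

Let $\cU$ be a Borel subbundle of a tensor bundle $\sE$ over $Q$ that is $\Gamma$-invariant Lebesgue almost everywhere. Fix an ergodic measure $\nu$. The \emph{core} $\cU'_x$ is the set of values at $x$ of those polynomial fields on $W^u(x)$ that lie in $\cU$ Lebesgue almost everywhere. It is a measurable $f$-invariant subbundle, defined $\nu$-almost everywhere.

\begin{lemma}\label{l.approx}
The following holds for $\nu$-almost every $x$. Let $v\in\sE_x$, $a,b\in\R$ and $r>0$. Suppose that for $n$ in a set of positive density there are fields $w_n$ on the unstable disc of radius $r$ about $f^nx$ such that $\|w_n\|_{C^k}=O(e^{bn})$ for every $k$, and
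\[
|w_n(f^nx)-f^n_*v|+\esssup\dist(w_n,\cU)=O(e^{an}).
\]
Then $v\in\cU'_x+\sE_x^{\le a}$. If $\sE=T^*Q$ and the $w_n$ are exact, the same holds for the core defined using only exact forms.
\end{lemma}

\begin{proof}
Fix $\eps>0$ and a large $k$. Let $D(y)$ be the unit unstable disc about $y$. There is a set $K$ of measure as close to $1$ as we wish on which the charts $\Psi_y|D(y)$ and their inverses are bounded in $C^{k+2}$, and
\begin{equation}\label{e.semi}
\dist(P(y),\cU_y')\le c\,\esssup_{D(y)}\dist(P,\cU)\qquad(P\in\cP^k_y).
\end{equation}
Indeed, both sides are seminorms on a finite dimensional space, so we only need that a field $P$ lying in $\cU$ on $D(y)$ does so on the whole leaf. The space of fields in $\cP^k_y$ that lie in $\cU$ near $y$ is equivariant, and all of them lie in $\cU$ on a common disc of measurable radius. Recurrence under $f^{-1}$ and the expansion of $f$ show that they lie in $\cU$ on the whole leaf.

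By Birkhoff's theorem there are infinitely many of the given times $n$, and integers $l\in[\eps n,2\eps n]$, such that $f^nx$ and $f^{n+l}x$ are in $K$. Let $P$ be the Taylor polynomial of degree $k$ of $w_n$ at $f^nx$, in the chart $\Psi_{f^nx}$. It is exact if $w_n$ is. The set $f^{-l}D(f^{n+l}x)$ has diameter $O(e^{-c_1l})$, where $c_1>0$ depends only on $f$. On it $|P-w_n|=O(e^{bn-c_1kl})$, which is $O(e^{an})$ for large $k$. Apply \eqref{e.semi} to $f^l_*P$ to get
\[
\dist(f_*^{n+l}v,\cU')=O(e^{an+c_2l}),
\]
with $c_2$ independent of $k$ and $\eps$. So the exponent of $v$ in $\sE/\cU'$ is at most $a+O(\eps)$. Let $\eps\to0$.
\end{proof}

\begin{proposition}\label{p.core}
For $\nu=\mu$, the core $\cU'$ agrees almost everywhere with a structure.
\end{proposition}

\begin{proof}
\emph{Holonomy invariance.} Let $x,y$ be typical points on one stable leaf, and identify $\sE_x$ with $\sE_y$ by the holonomy. The distance $t_n$ between $f^nx$ and $f^ny$ is $e^{-n|\chi_d|+o(n)}$.

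Let $v\in\cU'_y$ belong to the Oseledets space of exponent $b$. Whenever $f^ny$ lies in a suitable fixed set of positive measure, $f^n_*v$ extends to a polynomial field lying in $\cU$ whose $C^k$ norm on $D(f^ny)$ is $O(|f^n_*v|)$ for each $k$. Write the discs about $f^nx$ and $f^ny$ as graphs over one subspace, and copy this field to the first disc using these coordinates. In the same coordinates the holonomy is $O(t_n)$-close to the identity in $C^1$, since $E^s_f$ and $E^u_f$ are $C^1$. The holonomy preserves $\cU$, so the copy is within $O(t_n|f^n_*v|)$ of $\cU$. Lemma \ref{l.approx} gives
\begin{equation}\label{e.gap}
v\in\cU'_x+\sE_x^{\le b-|\chi_d|}.
\end{equation}

The Oseledets splittings of $TQ$ at $x$ and $y$ define the same filtration $E^{\le\chi}$. Let $g$ be the linear map that takes the first splitting to the second and is the identity on the quotients of this filtration. On $\sE_x$ write $g=I+\sum_{\alpha>0}g_\alpha$, where $g_\alpha$ lowers the exponent by $\alpha$. The spaces $\cU'_x$ and $g^{-1}\cU'_y$ are graded and have equal dimension. Comparing components in \eqref{e.gap} shows that they coincide, and that $g_\alpha$ preserves $\cU'_x$ for all $\alpha<|\chi_d|$.

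Now $\log g$ acts on $\sE_x$ as the derivation induced by an endomorphism of $TQ$. So each of its components lowers the exponent by at most
\[
\chi_1-\chi_{d-1}<\chi_1+\dots+\chi_{d-1}=|\chi_d| .
\]
These components are therefore polynomials in the maps $g_\alpha$ with $\alpha<|\chi_d|$. Thus $\log g$ and $g$ preserve $\cU'_x$, and $\cU'_y=\cU'_x$.

\emph{Continuity.} We have shown that $\cU'$ descends to a $\Gamma$-invariant bundle defined almost everywhere on $Q$. On a typical leaf it is spanned by polynomial fields, so it is smooth on some disc $D$. The largest open subset of $Q$ on which it has a continuous version is nonempty and $\Z^d$-invariant, hence equal to $Q$. Call this version $\sigma$.

\emph{Smoothness.} We spread the regularity from $D$ by iteration; compare \cite{LP}. Take $x\in D$ whose forward orbit under each positive power of $f$ is dense. Let $M_n$ be the supremum of $|D^k\sigma|$ on the unstable disc of radius $r\le1$ about $f^nx$, in uniform charts. Let $\omega(r)$ be a modulus of continuity of $\sigma$. Differentiate the relation $\sigma=f^l_*\sigma$ $k$ times. The term with $D^k\sigma$ has coefficient at most $ce^{(c_2-c_1k)l}$. Interpolation between $\omega(r)$ and $M_n$ bounds the other terms, and gives
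\[
M_{n+l}\le\big(ce^{(c_2-c_1k)l}+c_l\,\omega(r)^{1/k}\big)(M_n+r^{-k})+c_l .
\]
Here $c$ depends on $k$, and $c_l$ on $k$ and $l$. For any $k>c_2/c_1$ choose $l$ large and then $r$ small. The sequence $(M_{nl})_n$ is then bounded. The corresponding discs accumulate everywhere and $\sigma$ is continuous, so $\sigma$ is a structure.
\end{proof}

\subsection{The structure group}

We use the following remark repeatedly.
\begin{itemize}
\item[(O)] Suppose that a continuous field of objects on $\R^d$ is given, in local frames or jets of charts, by points of a real algebraic variety on which the changes of frame act algebraically. If the orbit of this point is constant along stable leaves and $k\Z^d$-periodic, then it is constant.
\end{itemize}
Indeed, stable leaves are dense modulo $k\Z^d$, so any two of these orbits have the same closure, and algebraic orbits are locally closed. In particular the ranks of such fields of linear maps are constant.

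Choose a structure whose stabilizer in $\mathrm{GL}(d-1,\R)$ has the least possible dimension, and let $\g$ be the Lie algebra of this stabilizer. By (O), the frames in which the structure takes a given value form a principal bundle over the contractible space $Q$, with finitely many components. Fix one component and call its elements \emph{adapted frames}. We pass to a finite cover and an iterate so that $\Gamma$ preserves it.

Every $\g$-invariant subspace of a tensor space defines a structure. Conversely, $\g$ preserves every structure, since otherwise the direct sum with the chosen one would have a smaller stabilizer. By minimality of the action on $Q$, every structure is constant in adapted frames.

If $F\subset TQ$ is a structure, the bracket $\Lambda^2F\to TQ/F$ does not depend on the unstable leaf used to compute it. To see this, let $\varphi$ be a holonomy and $\alpha$ a smooth form on its target that annihilates $F$. Since $\varphi$ is $C^1$, we have $d\varphi^*\alpha=\varphi^*d\alpha$ as distributions. For smooth sections $Y,Z$ of $F$ this reads $\varphi^*d\alpha(Y,Z)=-\varphi^*\alpha([Y,Z])$, which is the claim. The same holds for complex subbundles. So the graphs of these brackets, and the subbundles generated by brackets, are structures.

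\subsection{Invariant foliations}

\begin{proposition}\label{p.quot}
Let $E\subset TQ$ be a nonzero integrable structure. Then $\pi$ maps its leaves to the cosets of an $L$-invariant subspace $V_1\subset E^u$, and the exponents of $f$ on $E^u_f/E$ are those of $L$ on $E^u/V_1$.
\end{proposition}

\begin{proof}
The image under $\pi$ is a topological foliation invariant under a dense group of translations, hence under all translations. Its leaf through $0$ is a path connected subgroup, that is, a subspace $V_1$. It is $L$-invariant, so translations by $V_1$ are ergodic for Haar measure.

We use the normal forms of the measure $\nu=h^{-1}_*\mu$. Every covector that annihilates $E$ is the differential of a local first integral of $E$, with uniform bounds. Apply the exact version of Lemma \ref{l.approx} to the annihilator of $E$, with $a$ very negative. For some $k$ and $\nu$-almost every $x$, the first integrals $\varphi\in\cP^k_x$ then include transverse coordinates for the foliation near $x$. Let $\mathcal I_x$ be the finite dimensional space of the functions
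\[
v\mapsto\varphi\big(h^{-1}(hx+v)\big),\qquad v\in E^u/V_1 .
\]
Adding $w\in E^u$ to $hx$ translates $\mathcal I_x$ by $w$. In particular $\mathcal I_x$ is unchanged if $w\in V_1$. By ergodicity it is almost everywhere equal to one space $\mathcal I$, which is therefore invariant under all translations.

A finite dimensional translation invariant space of continuous functions consists of smooth functions, and the span of their differentials has constant dimension. Near $0$ all elements of $\mathcal I$ are smooth functions of the transverse coordinates, and these form a local homeomorphism. By Sard's theorem that dimension is $\dim E^u/V_1$, so the transverse coordinates form a local diffeomorphism.

Thus $\pi:Q\to E^u/V_1$ is a $C^1$ submersion with kernel $E$ on an open set. By minimality of the $\Z^d$-action this holds everywhere. Its derivative is periodic and conjugates $Df$ on $E^u_f/E$ to $L$.
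\end{proof}

\section{Proof of Theorem C}\label{s.C}

The case $d=2$ is trivial, and after taking inverses we may assume $\dim E^s=1$. Let $E\subset TQ$ be a nonzero integrable structure of least rank, and let $V_1$ be given by Proposition \ref{p.quot}. It suffices to show that the exponents of $f$ on $E$ are either distinct or equal to those of $L|V_1$.

Let $F\subset E$ be a nonzero structure of least rank. Then $\g$ acts irreducibly on $F$. The bundles $F_1=F$, $F_{i+1}=F_i+[F,F_i]$ are structures, and by the choice of $E$ they increase to $E$. In adapted frames the quotients $\m_i=F_i/F_{i-1}$, with $F_0=0$, form a fixed graded Lie algebra $\m$. On it $\g$ induces an algebra of derivations $\g_0$, as in \S\ref{ss.tanaka}.

Suppose that the prolongation is infinite dimensional. Write $F^\C=Z$ or $F^\C=Z\oplus\bar Z$, with $Z$ irreducible. We may assume that the rank one element given by (T) acts only on $Z$. Let $\mathfrak s$ be the ideal it generates in $\g_0^\C$. By (C), either $\dim Z=1$, or $\mathfrak s$ contains $\mathfrak{sl}(Z)$ or $\mathfrak{sp}(Z)$. In all cases $\mathfrak sZ=Z$, while $\mathfrak s$ kills $\m_i^\C$ for $i\ge2$, and kills $\bar Z$ if that summand is present. Since $\mathfrak s$ acts by derivations, in $\m^\C$ we have
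\begin{equation}\label{e.symbol}
\m_3=0,\qquad\dim[Z,Z]\le1,\qquad[Z,\bar Z]=0\ \text{ if }F^\C=Z\oplus\bar Z .
\end{equation}
This leaves three cases.

\subsection{Infinite prolongation, real case}

Suppose $F^\C=Z$. Then either $\g_0\supset\mathfrak{sl}(F)$, or $\g_0$ lies between $\mathfrak{sp}(F)$ and $\mathfrak{sp}(F)\oplus\R I$. We show that the exponents on $E$ are distinct. If $\m_2\ne0$, it is a line and the bracket is a nondegenerate form on $F$. So the exponent of $\m_2$ minus any exponent of $F$ is again an exponent of $F$, and is positive. It is therefore enough to consider $F$.

Assume that $\dim F^\chi\ge2$. By compactness there is an invariant family $\varrho$ of probabilities on $\mathbb PF^\chi$. It determines canonically a nonzero proper subspace $Y\subset\Sym^rF^\chi$, as follows. If $\varrho$ charges some proper subspace, consider the charged subspaces of least dimension, and among them those of greatest mass. Let $r$ be their number, and let $Y$ be spanned by the $r$-th powers of their vectors. Otherwise there is a unique inner product, up to scale, for which $\int v\otimes v\,|v|^{-2}d\varrho$ is scalar; it minimizes the strictly convex function $\int\log|v|^2d\varrho$ on inner products of fixed determinant. Let $r=2$ and let $Y$ be the line of the dual form. By ergodicity $r$ and $\dim Y$ are constant. By Lemma \ref{l.ip}, $Y$ is invariant under both transports.

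Put $j=\dim F^{>\chi}$ and $\sE=\Sym^r\Lambda^{j+1}F$. The top Oseledets space of $\sE$ is
\[
\sE^{\rm top}=(\Lambda^jF^{>\chi})^{\otimes r}\otimes\Sym^rF^\chi .
\]
Let $U\subset\sE^{\rm top}$ correspond to $Y$, and let $\cU$ be the sum of $U$ and all the slower Oseledets spaces of $\sE$. Stable invariance of $Y$ shows that $\cU$ descends to a $\Gamma$-invariant bundle defined almost everywhere on $Q$.

Unstable invariance shows that, near almost every point, $U$ agrees almost everywhere on the unstable leaf with a smooth bundle. Here we use that $F^{>\chi}$ and $F^{\ge\chi}$ are intersections of leafwise smooth bundles and have almost everywhere constant rank. By Lemma \ref{l.approx} with $a$ very negative, $U\subset\cU'\subset\cU$. Hence $\cU'\cap\sE^{\rm top}=U$.

By Proposition \ref{p.core}, $\g$ preserves $\cU'$. So the elements of $\g_0$ that preserve the Oseledets splitting of $F$ preserve $Y$. These elements induce on $F^\chi$ an algebra containing $\mathfrak{sl}(F^\chi)$ or $\mathfrak{sp}(F^\chi)$; in the symplectic case this is because the form pairs the Oseledets spaces. Both algebras are irreducible on $\Sym^rF^\chi$, a contradiction.

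\subsection{Infinite prolongation, complex case}

In this case and the next we show that the exponents on $E$ are those of $L|V_1$. Fix an unstable leaf. For $v\in E^u$ let $T_v$ be the homeomorphism of this leaf that $\pi$ turns into the translation by $v$. It is enough to prove:
\begin{itemize}
\item[$(*)$] for $v\in V_1$, the map $T_v$ is smooth on each leaf $\Sigma$ of $E$.
\end{itemize}
Indeed, a continuous action of a Lie group by diffeomorphisms is smooth \cite[Chapter V]{MZ}. So $\pi$ is a diffeomorphism from each $\Sigma$ to a coset of $V_1$, and its derivative is a measurable conjugacy between $Df|E$ and $L|V_1$.

Note that $T_v$ is a locally uniform limit of maps $T_n$, each a deck transformation followed by a stable holonomy. These are $C^1$, preserve all structures, and send $\Sigma$ to leaves $\Sigma_n$ converging to $\Sigma$.

Suppose now $F^\C=Z\oplus\bar Z$, and let $Z^+\subset E^\C$ be spanned by $Z$ and the brackets of its sections. The algebra $\bar{\mathfrak s}$ kills $\Lambda^2Z$ and no nonzero vector of $\bar Z$. The bracket $\Lambda^2Z\to E^\C/Z$ is $\g$-equivariant, so $Z^+\cap F^\C=Z$. By \eqref{e.symbol}, $Z^++\bar Z^+=E^\C$, and $Z^+\cap\bar Z^+$ has rank at most one. A real line field is integrable, so this intersection is zero by the choice of $E$.

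We obtain an almost complex structure on the leaves of $E$, for which the maps $T_n:\Sigma\to\Sigma_n$ are pseudoholomorphic. They converge uniformly, so in small fixed charts they satisfy $|\bar\partial T_n|\le\eps|DT_n|$ with $\eps$ as small as we wish. Interior $L^p$ and Schauder estimates bound all their derivatives. This proves $(*)$.

\subsection{Finite prolongation}

By Chevalley's theorem, the adapted frames define a line field $\sigma$ in a tensor bundle of $E$ whose stabilizer has Lie algebra $\g|E$. A vector field $X$ on a leaf of $E$ is \emph{Killing} if $\cL_X\sigma=0$.

\smallskip
\emph{Step 1: the Killing equation has finite type.} Take a smooth adapted frame $(Z_a)$ of a leaf, compatible with the flag, and put $\deg a=i$ if $Z_a$ represents an element of $\m_i$. Write $X=\sum x^aZ_a$ and $[Z_b,X]=\sum M^a_bZ_a$. Knowing $\cL_X\sigma$ amounts to knowing $M$ modulo $\g|E$. For $\deg b=1$, the Killing equation says that $M^a_b=0$ if $\deg a>1$, and that the remaining block lies in $\g_0$.

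Give the expression $Z_{b_1}\cdots Z_{b_l}x^a$ the weight $\sum\deg b_i-\deg a$. Up to terms of lower weight, the $Z_a$ commute as in $\m$, and the equations above are those that define the prolongation. The latter have no nonzero homogeneous solution of some large weight $N$. By duality, every expression of weight $N$ is a combination of derivatives of the equations and of expressions of lower weight. So the vector $\mathbf j$ of all expressions of weight less than $N$ satisfies
\[
Z_b\mathbf j=A_b\,\mathbf j+D_b(\cL_X\sigma),
\]
with smooth matrices $A_b$ and smooth differential operators $D_b$. This holds first for $\deg b=1$ and then, taking brackets, for all $b$. It also holds for distributions. Consequently, if $X$ is $C^1$ and $\cL_X\sigma$ is smooth, then $X$ is smooth, with uniform bounds. Moreover, a formal Killing field is determined by a jet of fixed order.

\smallskip
\emph{Step 2: stable holonomies between leaves of $E$ are smooth.} Let $t$ be a local $C^{1+\beta}$ submersion whose level sets are the unstable leaves. Let $Y$ be the stable vector field with $dt(Y)=1$. It is $C^1$ along unstable leaves, with H\"older derivative. Indeed $E^s_f$ is $C^{1+\beta}$, and $dt=e^g\alpha$ for a $C^{1+\beta}$ form $\alpha$, where $dg|E^u_f$ is determined by $d\alpha$.

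Write the plaques of $E$ met by one stable segment as graphs over a fixed subspace, indexed by $t$. In these coordinates $\sigma$ is a uniformly smooth family $\sigma_t$. The holonomies are the flow of the projection $X_t$ of $Y$, and $X_t$, $DX_t$ are H\"older in all variables. The holonomies preserve $\sigma$, so
\[
\cL_{X_t}\sigma_t=\eps^{-1}(\sigma_t-\sigma_{t+\eps})+O(\eps^{\beta'})
\]
for some $\beta'>0$. The difference quotients are $O(1/\eps)$ in every $C^k$ norm. For $\eps=2^{-n}$, interpolation shows that consecutive ones differ by $O(2^{-n\beta'(1-j/k)+nj/k})$ in $C^j$. Taking $k$ much larger than $j$, we see that $\cL_{X_t}\sigma_t$ is smooth, uniformly in $t$. By Step 1 so is $X_t$, and hence so is its flow.

\smallskip
\emph{Step 3: the Killing fields are transitive.} By Step 2 we may apply (O) to leafwise jets of any order. Thus the $k$-jets that solve the Killing equation to order $k-1$ form vector bundles, and the projections between them have constant rank. The stable images $\mathcal R_k$ of these projections consist of the jets of formal solutions. By Step 1, $\mathcal R_{k+1}\to\mathcal R_k$ is bijective for large $k$. By the Frobenius theorem, every formal solution is then the jet of a local Killing field, which extends to the simply connected leaf.

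So the Killing algebras $\h_x$ form a continuous bundle of isomorphic Lie algebras, smooth along unstable leaves, on which $\Gamma$ and the holonomies act. By (O) again, for every $k$ the $k$-jets of $\sigma$ along a leaf lie in one orbit of the group of jets of charts. Differentiating this relation shows that each vector of $E$ extends to a field that is Killing to any given order. Hence the evaluation $\h_x\to E_x$ is onto. Let $\mathfrak p_x$ be its kernel.

\smallskip
\emph{Step 4: proof of $(*)$.} Suppose first that $\h$ is not semisimple. Let $\mathfrak a$ be the last nonzero term of the derived series of its radical. The values of $\mathfrak a$ form a nonzero integrable structure, which must be $E$. The commuting fields of $\mathfrak a$ therefore define affine charts on the leaves, depending continuously on the leaf. In these charts the maps $T_n$ are affine, and so is their limit.

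Suppose now that $\h$ is semisimple. At a typical point its Oseledets splitting is a grading, so $\h^{\le0}$ is parabolic. It is contained in $\mathfrak p$, because the exponents on $E$ are positive. Hence $\mathfrak p$ is parabolic, at every point by (O). It contains no nonzero ideal, since the fields of such an ideal would vanish identically.

The maps $y\mapsto\mathfrak p_y$ are local charts from the leaves to the flag manifold of conjugates of $\mathfrak p$, and can be chosen continuously in the leaf. In them $T_n$ is given by some $g_n\in\Aut(\h)$. After passing to a subsequence and changing the target charts, we may take $g_n$ in the identity component. If $(g_n)$ is unbounded, use the Cartan decomposition $g_n=k_na_nk_n'$. On an open dense cell $a_n$ acts as a diagonal matrix with entries at most $1$. Along a subsequence one entry tends to $0$, since $\mathfrak p$ contains no nonzero ideal. The limit of $g_n$ is then injective on no open set, whereas $T_v$ is a homeomorphism. So $(g_n)$ is bounded and $T_v$ is smooth.

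This proves $(*)$ and completes the proof of Theorem C. \qed

\section{Proof of Theorem A}\label{s.A}

Conditions a) and b) are necessary, and c) follows from Theorem C.

Conversely, let $\eta$ satisfy a), b) and c). Taking inverses if needed, assume $u=d-1$. Let $\chi$ occur $k\ge2$ times in $\eta$. By c) and Lemma \ref{l.smyth}, its multiplicity for $L$ is $k-1$ or $k$. Let $W$ be the sum of the Lyapunov spaces of $L$ for all these values $\chi$, and let $V^u$ be the sum of the other unstable Lyapunov spaces. Removing the spectrum of $L|W$ from $\eta$ leaves a list $\xi$ without repetitions, with $\dim V^u$ positive entries and one negative entry.

If b) is strict, apply Theorem B to $V=V^u\oplus E^s$ and $\xi$. If b) is an equality, then $\eta_d=\lambda_d$, and we apply Theorem B to $V=V^u$ and the positive entries of $\xi$. In both cases we obtain a real-analytic $f\in\An$ with spectrum $\eta$. \qed

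\end{document}
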